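\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheoremstyle{upright}{12pt}{12pt}{}{}{\bfseries}{:}{ }{}
\theoremstyle{upright}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\mk}{{\mathsf m}_k}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\ \rule{5pt}{5pt}\par\medskip}
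\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\begin{center}
{\LARGE\bf Hyperk\"ahler manifolds\\[2mm] collapsing to a segment}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small \hspace{0.08\linewidth}
\begin{minipage}[t]{0.76\linewidth}
{\bf Abstract} An irreducible hyperk\"ahler manifold is a compact
Riemannian $4n$-manifold with holonomy $Sp(n)$. The known collapsed
Gromov--Hausdorff limits of such manifolds have dimension $n$, $2n$
or $3n$. We prove that for every $n\geq 2$ the Hilbert scheme of $n$
points on a K3 surface carries hyperk\"ahler metrics which collapse
to a segment. Every dimension $d\geq 1$ occurs when $n\geq 4d^{3/2}$;
the limit is a Euclidean simplex with an explicit polynomial density.
It follows that the Odaka--Oshima description of the limits of K3
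metrics by a Satake compactification fails for all $n\geq 2$.
\end{minipage}
}

\tableofcontents

\section{Introduction}

\subsection{Collapsing of hyperk\"ahler manifolds: an introduction}

\begin{definition}
A compact Riemannian manifold $(M,g)$ of dimension $4n$ is called
{\bf irreducible hyperk\"ahler} if its holonomy group is $Sp(n)$. It is
{\bf of $K3^{[n]}$ type} if, with one of its parallel complex structures,
it is a deformation of the Hilbert scheme $S^{[n]}$ of a K3 surface $S$
(\cite{Beauville83}).
\end{definition}

We always normalize the Riemannian measure $\vol$ to have mass 1.
Hyperk\"ahler metrics are Ricci-flat. Therefore any sequence of them of
fixed dimension and diameter has a subsequence which converges in the
measured Gromov--Hausdorff sense (\cite{CC97}). The sequence
{\bf collapses} if the limit has dimension less than $4n$.

For $n=1$, collapsing is well understood. M. Gross and P. Wilson
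\cite{GW} collapsed a K3 surface to a 2-sphere, and L. Foscolo
\cite{Foscolo} to the orbifold $T^3/\pm1$. Collapsing to a segment was
constructed by G. Chen and X. Chen \cite{ChenChen} and by H.-J. Hein,
S. Sun, J. Viaclovsky and R. Zhang \cite{HSVZ}. The limits were
classified by Sun and Zhang \cite{SZ}. For $n\geq 2$, there are two
standard sources of examples.

\begin{example}
Shrinking the fibers of a Lagrangian fibration $M\to\C P^n$, one obtains
a limit of dimension $2n$ (\cite{GTZ}, \cite{TZ}). By hyperk\"ahler
rotation, this also governs maximal degenerations; see the recent work
of P. Engel and M. Mauri \cite{EM} on the SYZ conjecture.
\end{example}

\begin{example}
Shrinking the exceptional divisor of $S^{[n]}$, one approaches the
orbifold $\Sym^nS$ (\cite{RZ}). If $S$ is then collapsed, the limit is a
symmetric power, of dimension $n$, $2n$ or $3n$.
\end{example}

Algebraic geometry also produces multiples of $n$. J. Koll\'ar, R. Laza,
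G. Sacc\`a and C. Voisin \cite{KLSV} proved that the dual complex of a
minimal projective degeneration of hyperk\"ahler manifolds has dimension
$0$, $n$ or $2n$. In particular, the degenerations used in \cite{SZCY} to
collapse Calabi--Yau manifolds to a segment have no hyperk\"ahler
counterpart for $n\geq2$. To our knowledge, the following question has
remained open.

\begin{question}\label{Q1}
Can irreducible hyperk\"ahler $4n$-manifolds of diameter 1 collapse to a
space of dimension other than $n$, $2n$, $3n$?
\end{question}

\subsection{Periods and limits of small dimension}

Let $\Lambda=U^3\oplus E_8(-1)^2\oplus\langle 2-2n\rangle$ be the second
cohomology lattice of a manifold of $K3^{[n]}$ type, with the
Beauville--Bogomolov--Fujiki form (for $n=1$, omit the last summand).
Fix a connected component of the moduli space of marked manifolds, and
let $\Gamma\subset O(\Lambda)$ be its stabilizer, {\bf the monodromy
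group}. Denote by $\mathcal D$ the symmetric space of positive 3-planes
in $\Lambda_\R$.

\begin{definition}
{\bf The period} of a hyperk\"ahler metric is the point of
$\Gamma\backslash\mathcal D$ given by the classes of its parallel
2-forms. {\bf The adjoint Satake compactification}
$\overline{\Gamma\backslash\mathcal D}$ is the Satake compactification
associated with the adjoint representation of $SO(\Lambda_\R)$
(\cite{Satake}, \cite{OO}).
\end{definition}

Y. Odaka and Y. Oshima \cite{OO} conjectured that this space describes
all limits of K3 metrics. Their conjecture was proved by Z. Ouyang and
G. Tian.

\begin{theorem}[\cite{OT}]\label{K3}
For $n=1$, the map taking a period to the corresponding metric space of
diameter 1 extends to a map on $\overline{\Gamma\backslash\mathcal D}$
which is continuous in the Gromov--Hausdorff topology.
\end{theorem}

Odaka and Oshima also proposed to extend their picture to hyperk\"ahler
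manifolds of higher dimension. We answer Question \ref{Q1}, and deduce
that Theorem \ref{K3} has no such extension.

\begin{definition}
Consider the simplex
$\Delta^d=\{0\leq x_1\leq\dots\leq x_d\leq1\}\subset\R^d$ with the
Euclidean metric. Put $x_0=0$, $x_{d+1}=1$ and $\mu_m(x)=x_{m+1}-x_m$.
For positive integers $k_0,\dots,k_d$ with sum $n+1$, {\bf the Dirichlet
measure} is the probability measure
\[
\mk=n!\prod_{m=0}^d\frac{\mu_m(x)^{k_m-1}}{(k_m-1)!}\;dx_1\cdots dx_d
\quad\text{on }\Delta^d.
\]
\end{definition}

\begin{theorem}\label{main}
Let $n\geq2$ and $d\geq1$. Assume that $|n-2ad|\leq1$ for some integer
$a$, or that $n\geq4d^{3/2}$. Then there is a sequence of irreducible
hyperk\"ahler manifolds of $K3^{[n]}$ type which converges in the
measured Gromov--Hausdorff sense to $(\Delta^d,\mk)$, for some
$k=(k_0,\dots,k_d)$.

In particular, for every $n\geq2$ such manifolds collapse to the segment
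$[0,1]$, with limit measure proportional to
$x^{\lceil n/2\rceil-1}(1-x)^{\lfloor n/2\rfloor}dx$.
\end{theorem}

\pf See Section \ref{S:proofs}, after Theorem \ref{precise}. \epf

\begin{theorem}\label{satake}
For every $n\geq2$ there are two sequences of hyperk\"ahler manifolds of
$K3^{[n]}$ type and diameter 1 with the following properties. Their
periods converge to the same point of
$\overline{\Gamma\backslash\mathcal D}$. The first sequence collapses to
a segment, and the second to an $n$-dimensional simplex. Therefore the
statement of Theorem \ref{K3} is false for all $n\geq2$.
\end{theorem}

\pf See Subsection \ref{S:periods}. \epf

The construction goes as follows. A linear system $\C P^n$ on a K3
surface is the base of a Lagrangian fibration. Shrinking the fibers gives
a K\"ahler metric on $\C P^n$, and its volume form is the distribution of
the curve through $n$ random points of the surface. We let the surface
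develop a long neck. For suitable linear systems, the curve remembers the
positions along the neck of only $d$ of the $n$ points. These positions
become the coordinates on $\Delta^d$.

The passage from asymptotics of volume forms to collapsing follows the
approach to Calabi--Yau degenerations developed by S. Boucksom and
M. Jonsson \cite{BJ} and Y. Li \cite{Li}. Our model metrics are
instances of the generalized Calabi ansatz (\cite{Calabi}, \cite{Li}).

\section{Introduction to the geometry of Lagrangian fibrations}

This section collects what we need about Lagrangian fibrations and about
convergence under a Ricci curvature bound. We follow \cite{GTZ},
\cite{Beauville99} and \cite{CC96}.

We normalize $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and
denote by $h$ the hyperplane class of $\C P^n$. The symbol
$\|\cdot\|_{TV}$ is the total variation norm of a measure, and $\|df\|$
is the operator norm. Functions $\phi_i$, possibly defined on different
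probability spaces, {\bf tend to 0 in measure} if the measure of
$\{|\phi_i|>\delta\}$ tends to 0 for each $\delta>0$.

\subsection{Shrinking the fibers}

Let $M$ be a projective irreducible holomorphically symplectic manifold
of complex dimension $2n$, with symplectic form $\sigma$. Let
$\pi\colon M\to\C P^n$ be a Lagrangian fibration, $B\subset\C P^n$ the
set of its regular values, and $\kappa$ an ample class on $M$. For
$\epsilon>0$, the class $\pi^*h+\epsilon\kappa$ contains a Ricci-flat
K\"ahler form $\omega_\epsilon$ (\cite{Yau}), with holonomy $Sp(n)$
(\cite{Beauville83}). Its measure $\vol$ is proportional to
$(\sigma\wedge\bar\sigma)^n$, and so does not depend on $\epsilon$. We
call $\nu=\pi_*\vol$ {\bf the base measure}.

\begin{theorem}[{\cite{Tosatti}, \cite[Theorem 1.1]{GTZ}}]\label{GTZ}
There is a closed positive $(1,1)$-current $\omega_B$ in the class $h$,
with bounded local potentials, which is a K\"ahler form on $B$ and
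satisfies $\omega_B^n=\nu$. As $\epsilon\to0$, the forms
$\omega_\epsilon$ converge to $\pi^*\omega_B$ uniformly on compact
subsets of $\pi^{-1}(B)$.
\end{theorem}

Products of currents with bounded potentials put no mass on proper
analytic subsets (\cite{BT}). Hence any smooth semipositive form $\theta$
in the class $h$ satisfies
\begin{equation}\label{mass}
\int_B\theta^j\wedge\omega_B^{n-j}=1,\qquad 0\leq j\leq n.
\end{equation}

\begin{lemma}\label{fibers}
Equip $M$ with $\omega_\epsilon$ and $B$ with $\omega_B$, and let
$\dist_B$ be the length metric of $B$. Then
\begin{description}
\item[(i)] $\limsup_{\epsilon\to0}\dist(p,q)\leq\dist_B(\pi(p),\pi(q))$
for all $p,q\in\pi^{-1}(B)$.
\item[(ii)] For $\theta$ as above,
$\int_M\tr_{\omega_\epsilon}\pi^*\theta\,d\vol$ is at most $2n$, and
tends to $n$ as $\epsilon\to0$.
\item[(iii)] $\|d\pi\|\to1$ in measure as $\epsilon\to0$.
\end{description}
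\end{lemma}

\pf A piecewise smooth path in $B$ from $\pi(p)$ to $\pi(q)$ can be
lifted to a path starting at $p$, and then continued inside a fiber to
$q$. By Theorem \ref{GTZ}, the length of the resulting path tends to the
length of the original one. This gives (i). The integral in (ii) equals
\[
2n\,\frac{\pi^*h\cdot(\pi^*h+\epsilon\kappa)^{2n-1}}
{(\pi^*h+\epsilon\kappa)^{2n}}\leq 2n.
\]
Since $h^{n+1}=0$, its limit is $2n\binom{2n-1}{n}/\binom{2n}{n}=n$.

For (iii), consider the Hermitian forms
$A_\epsilon(\alpha)=|\pi^*\alpha|^2_{\omega_\epsilon}$ and
$A(\alpha)=|\alpha|^2_{\omega_B}$ on the bundle $\pi^*\Omega^1_B$. At each
point, Theorem \ref{GTZ} applied to a fixed complement of the fiber gives
$A_\epsilon\geq(1-o(1))A$. Let $\tau_\epsilon$ and $\tau$ be the traces
of these forms with respect to the Fubini--Study metric. By dominated
convergence, $\int(\tau-\tau_\epsilon)_+\to0$. By (ii) and \eqref{mass},
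$\int\tau_\epsilon\to n=\int\tau$. Thus $\tau_\epsilon\to\tau$ in $L^1$.
Together with the lower bound for $A_\epsilon$, this implies that
$A_\epsilon\to A$ in measure. \epf

\subsection{Beauville--Mukai systems}

We use two Lagrangian fibrations associated with a projective K3 surface
$S$. In both of them the base is a complete linear system $|H|=\C P^n$
on $S$.

\begin{example}\label{BM}
Let $H$ be a base point free line bundle with $H^2=2n-2>0$. Fix a
polarization of $S$, and let $M$ be the moduli space of semistable
sheaves with Mukai vector $(0,H,1)$. These sheaves have Euler
characteristic 1, so they are all stable. The space $M$ is a projective
manifold of $K3^{[n]}$ type, and the support map $\pi\colon M\to|H|$ is a
Lagrangian fibration, called {\bf the Beauville--Mukai system}. Its fiber
over a smooth curve $C$ is $\operatorname{Pic}^nC$, and $C$ has genus
$n$. There is a natural Hodge isometry of $H^2(M,\Z)$ with the
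orthogonal complement of $(0,H,1)$ in the Mukai lattice, which takes
$\pi^*h$ to $\pm(0,0,1)$. See \cite{Mukai}, \cite{Yoshioka},
\cite{Markman14}.
\end{example}

\begin{example}\label{Hilb}
Let $S\to\C P^1$ be an elliptic fibration, and $H$ the pullback of
$\mathcal O(n)$. Then $M=S^{[n]}$ is fibered over $\Sym^n\C P^1=|H|$.
Here $\pi^*h$ is the class of an elliptic fiber in
$H^2(S,\Z)\subset H^2(M,\Z)$.
\end{example}

{\bf A random point} of $S$ is a point distributed according to the
probability measure proportional to $\sigma_S\wedge\bar\sigma_S$.

\begin{proposition}\label{random}
In both examples, $\nu$ is the distribution of the unique member of $|H|$
passing through $n$ independent random points of $S$.
\end{proposition}

\pf In Example \ref{Hilb} this is clear. In Example \ref{BM}, a general
line bundle of degree $n$ on a curve of genus $n$ has a unique effective
divisor, and $n$ general points of $S$ lie on a unique curve of $|H|$.
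This gives a birational map $S^{[n]}\dashrightarrow M$
(\cite{Beauville99}), whose composition with $\pi$ takes $n$ points to
the curve through them. A birational map identifies the holomorphic
volume forms up to a constant. \epf

\subsection{A criterion for convergence}

We need {\bf the segment inequality} of J. Cheeger and T. Colding
\cite[Theorem 2.11]{CC96}. Let $X$ be a complete $N$-manifold with Ricci
curvature bounded below. Let $K\subset X$ be a compact set of positive
volume which contains all minimal geodesics $\gamma_{pq}$ between its
points. Normalize the measure of $K$ to be 1. Then, for $\phi\geq0$,
\begin{equation}\label{segment}
\int_{K\times K}\Big(\int_{\gamma_{pq}}\phi\,ds\Big)dp\,dq
\leq C\int_K\phi,
\end{equation}
where $C$ depends only on $N$, the Ricci bound and an upper bound for
$\diam K$.

\begin{lemma}\label{criterion}
Let $M_i$ be compact connected $N$-manifolds of non-negative Ricci
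curvature, and $f_i\colon M_i\to\Delta^d$ smooth maps. Assume that
\begin{description}
\item[(i)] $(f_i)_*\vol\to\mk$ weakly;
\item[(ii)] $\big(\dist(p,q)-|f_i(p)-f_i(q)|\big)_+\to0$ in measure on
$M_i\times M_i$;
\item[(iii)] $\int_{M_i}(\|df_i\|-1)_+\,d\vol\to0$.
\end{description}
Then $M_i\to(\Delta^d,\mk)$ in the measured Gromov--Hausdorff sense.
\end{lemma}

\pf Put $L=\diam\Delta^d+1$. By (ii) and Fubini's theorem, there are
points $p_i$ with $\vol B(p_i,L)\to1$. If $\dist(p_i,q)=2L$, then
$B(q,L)$ is disjoint from $B(p_i,L)$, while the Bishop--Gromov inequality
gives $\vol B(q,L)\geq3^{-N}\vol B(p_i,L)$. For large $i$ this is
impossible, and so $\diam M_i\leq4L$.

We have
$|f_i(p)-f_i(q)|-\dist(p,q)\leq\int_{\gamma_{pq}}(\|df_i\|-1)_+\,ds$.
By \eqref{segment}, (iii) and (ii), the distortion
\[
D_i(p,q)=\big|\dist(p,q)-|f_i(p)-f_i(q)|\big|
\]
tends to 0 in measure. Choose $\delta_i\to0$ such that $\{D_i>\delta_i\}$
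has measure less than $\delta_i^2$. Let $G_i$ be the set of all $p$ with
$\vol\{q: D_i(p,q)>\delta_i\}\leq\delta_i$. Then
$\vol G_i\geq1-\delta_i$.

Fix $0<r<L$. For large $i$, every $r$-ball in $M_i$ has measure at least
$(r/4L)^N>2\delta_i$. Hence $G_i$ is $r$-dense. Moreover, for
$p,p'\in G_i$ there is $q\in B(p,r)$ with $D_i(p,q)\leq\delta_i$ and
$D_i(p',q)\leq\delta_i$, which gives $D_i(p,p')\leq2r+2\delta_i$. Since
$\mk$ has full support, (i) shows that $f_i(G_i)$ is $r$-dense in
$\Delta^d$ for large $i$. Thus, after being redefined on the sets
$M_i\setminus G_i$, the maps $f_i$ become Gromov--Hausdorff
approximations with error tending to 0, and they still satisfy (i). \epf

\section{Curves through random points of a Kummer surface}

In this section we choose the linear systems and find the asymptotics of
their base measures.

\subsection{The linear systems}\label{S:systems}

For $R>1$, let $E_R$ be the elliptic curve $z^2=v(v-1)(1-v/R)$. Fix
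another such curve $E=E_{R'}$, and denote its coordinates by $(u,w)$ in
place of $(v,z)$. Let $S_R$ be the minimal resolution of
$(E\times E_R)/\pm1$. This quotient is a double cover of
$\C P^1\times\C P^1$, with coordinates $(u,v)$ on the base and $y=wz$ on
the cover. Four of its sixteen nodes lie over {\bf the corners}
$u,v\in\{0,\infty\}$. Let $C_1,\dots,C_4\subset S_R$ be the corresponding
$(-2)$-curves, in cyclic order, with $C_1$ over $(0,0)$.

Choose integers $a,d\geq1$ and $p_1,\dots,p_4\geq0$ such that
\begin{equation}\label{admissible}
p_j+p_{j+1}\leq\min(a,d)\quad(j\in\Z/4),\qquad
n:=2ad+1-\sum p_j^2\geq2 .
\end{equation}
Let $H$ be the pullback of $\mathcal O(a,d)$, twisted by $-\sum p_jC_j$.
Then $H^2=2n-2$.

Near the node over $(0,0)$, the quotient is $\C^2/\pm1$ with coordinates
$(s_1,s_2)$, where $u=s_1^2$, $v=s_2^2$, and $y$ is $s_1s_2$ times a unit.
The other corners are similar. So the maximal ideal of the $j$-th corner
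pulls back to $\mathcal O(-C_j)$, and $S_R$ maps to the blow-up of
$\C P^1\times\C P^1$ in the four corners. The bundle $H$ is pulled back
from this toric surface, where it is nef by \eqref{admissible}. Therefore
$H$ is base point free. Let $\pi\colon M_R\to|H|$ be its Beauville--Mukai
system.

The sections of the pullback of $\mathcal O(a,d)$ have a basis
\begin{equation}\label{basis}
\begin{aligned}
&u^iv^m &&(0\leq i\leq a,\ 0\leq m\leq d),\\
&u^iv^{m-1}y &&(0\leq i\leq a-2,\ 1\leq m\leq d-1).
\end{aligned}
\end{equation}
At each corner, these sections have distinct leading monomials in
$s_1,s_2$. Hence $V=H^0(S_R,H)$ is spanned by a subset of \eqref{basis},
which does not depend on $R$. Grouping its elements by the index $m$, we
obtain
\[
V=V_0\oplus\dots\oplus V_d,\qquad k_m:=\dim V_m,\qquad\sum k_m=n+1 .
\]
The monomials $u^iv^m\in V$ are the lattice points of the rectangle
$[0,a]\times[0,d]$ with right isosceles triangles of legs $p_j$ cut off
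at the corners. Each row of this polygon contains a lattice point, so all
$k_m$ are positive.

We also allow {\bf the degenerate case} $a=0$, $d=n$, $p_j=0$. Then
$V_m=\C v^m$, and $M_R=S_R^{[n]}$ is fibered as in Example \ref{Hilb}.
All arguments below apply to it as well.

Over the annulus $1<|v|<R$ we can write $z=v\,r_R(v)$, where
$r_R(v)=\sqrt{1-1/v}\,\sqrt{1-v/R}$ with the principal branches. This
identifies the preimage of the annulus in $S_R$ with
$E\times\{1<|v|<R\}$. On this set, a section $c=(c_0,\dots,c_d)\in V$
becomes
\begin{equation}\label{neck}
\sum_{m=0}^d v^m\,c_m\big(u,\,r_R(v)\,w\big).
\end{equation}
Here we regard $V_m$ as a fixed space of polynomials in $(u,w)$ of degree
at most 1 in $w$, and so as a space of rational functions on $E$. From
now on $V$ is independent of $R$, and the base measures $\nu_R$ live on
the fixed projective space $\PP(V)$ of lines in $V$.

\subsection{Asymptotics of the base measure}

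Let $\mathcal U\subset\PP(V)$ be the set where all $c_m$ are non-zero.
It is a principal $(\C^*)^d$-bundle over $Y=\prod_m\PP(V_m)$, for the
action
\[
t\cdot c=\big(c_0,\ t_1^{-1}c_1,\ (t_1t_2)^{-1}c_2,\ \dots,\
(t_1\cdots t_d)^{-1}c_d\big).
\]
Fix Hermitian norms on the spaces $V_m$, and put
\begin{equation}\label{coordinates}
T=\log R^2,\qquad\lambda_m=\log|c_m|^2,\qquad
x_m=\frac{\lambda_{m-1}-\lambda_m}{T}\quad(1\leq m\leq d).
\end{equation}
The element $t$ adds $T^{-1}\log|t_m|^2$ to $x_m$. The set $P=\{x=0\}$ is
a compact connected principal $U(1)^d$-bundle over $Y$. The map $x$ and
the projection to $P$ along the orbits of $\R_{>0}^d$ give an
identification
\[
\mathcal U\cong\R^d\times P,
\]
which depends on $R$. For a probability measure $\rho$ on $Y$, let
$\tilde\rho$ be its $U(1)^d$-invariant lift to $P$.

\begin{proposition}\label{measure}
There are probability measures $\rho_m$ on $\PP(V_m)$, with the same null
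sets as the Lebesgue measure, such that
$\rho=\rho_0\otimes\dots\otimes\rho_d$ satisfies
\[
\|\nu_R-\mk\otimes\tilde\rho\|_{TV}\to0\quad\text{as }R\to\infty .
\]
\end{proposition}

\pf We use Proposition \ref{random}. Errors tending to 0 in total
variation can be ignored, since taking the image of a measure does not
increase them.

{\bf Step 1: the points.} The coordinate $v$ of a random point has
density proportional to $|v(v-1)(1-v/R)|^{-1}$. This function differs by
$O(1)$ in $L^1(\C)$ from the restriction of $|v|^{-2}$ to the annulus,
which has mass $2\pi\log R$. After ordering by $|v|$, we may thus assume
that the $n$ points are $(e_i,v_i)$, where $e=(e_i)$ is uniform on $E^n$,
and $\mathbf v=(v_i)$ is independent of $e$ and distributed by the Haar
measure of $(\C^*)^n$ restricted to
\[
1<|v_1|<\dots<|v_n|<R .
\]
Put $N_m=k_0+\dots+k_{m-1}$, so that $N_0=0$ and $N_{d+1}=n+1$. The
distribution of $\mathbf v$ is asymptotically invariant under
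translations by a compact subset of $(\C^*)^n$. So we may replace the
points $(e_{N_m},v_{N_m})$ by $(e_{N_m},\zeta_mv_{N_m})$ for
$1\leq m\leq d$, where the $\zeta_m$ are uniform on $1\leq|\zeta|\leq2$
and independent of everything else.

Call $\mathbf v$ {\bf separated} if $|v_1|$, $R/|v_n|$ and all
$|v_{i+1}/v_i|$ exceed $e^{\sqrt T}$. The probability of this tends to 1.

{\bf Step 2: the curve.} Put $t=(v_{N_1},\dots,v_{N_d})$, and write the
section vanishing at our points as $c=t\cdot b$. In \eqref{neck}, the
coefficient of $b_m$ is $\prod_{l=1}^m(v/v_{N_l})$. Let $\mathbf v$ be
separated. At the $i$-th point, $r_R$ tends to 1. If $N_m<i<N_{m+1}$,
the $m$-th coefficient dominates all others. If $i=N_m$, the coefficients
with indices $m-1$ and $m$ dominate, and their ratio is $\zeta_m$. After
rescaling, the $n$ linear equations for $b$ therefore converge to
\begin{equation}\label{limit}
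\begin{aligned}
b_m(e_i)&=0 &&(0\leq m\leq d,\ N_m<i<N_{m+1}),\\
b_{m-1}(e_{N_m})+\zeta_m\,b_m(e_{N_m})&=0 &&(1\leq m\leq d).
\end{aligned}
\end{equation}
The convergence is uniform in separated $\mathbf v$, and locally uniform
in $(e,\zeta)$ away from the poles of $u(e_i)$.

For general $e$, the first line of \eqref{limit} imposes $k_m-1$
independent conditions on $V_m$, and determines $[b_m]\in\PP(V_m)$. The
resulting rational map $E^{k_m-1}\dashrightarrow\PP(V_m)$ has finite
fibers, since a non-zero function on $E$ has finitely many zeros. Hence
it is dominant. Let $\rho_m$ be the image of the uniform measure under
this map. It has the same null sets as the Lebesgue measure.

For general $e_{N_m}$, the second line of \eqref{limit} determines the
relative scalings of the $b_m$, and they are all non-zero. So
\eqref{limit} has rank $n$ on a dense Zariski open subset of
$E^n\times(\C^*)^d$, where it has a unique solution
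$\beta(e,\zeta)\in\mathcal U$. Varying $\zeta$ moves $\beta$ along the
whole fiber of $\mathcal U\to Y$. Thus $\beta$ is dominant, and it is a
submersion on a smaller Zariski open set.

On this set, the solutions $b(e,\zeta)$ of the original equations
converge to $\beta$ locally uniformly. They are holomorphic, so they
converge locally in $C^1$. It follows that the images of the distribution
of $(e,\zeta)$ converge in total variation. Indeed, by approximation and
a partition of unity, it suffices to check this for a continuous density
supported in a small chart, and there it follows from the implicit
function theorem and the change of variables formula. The convergence is
uniform in separated $\mathbf v$. We may therefore replace $\nu_R$ by the
distribution of $t\cdot\beta$, where $t$ and $\beta$ are independent.

{\bf Step 3: the limit.} The arguments of the $t_m$ are uniform and
independent, also of the $|t_m|$. The numbers $T^{-1}\log|t_m|^2$ are the
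order statistics of ranks $N_1,\dots,N_d$ of $n$ independent uniform
points of $[0,1]$. Their joint distribution is $\mk$. Given $\beta$, the
$P$-component of $t\cdot\beta$ is thus uniform on the fiber of $P$ over
the image of $\beta$ in $Y$. The $x$-component is independent of it, and
is distributed by $\mk$ translated by a vector of size $O(1/T)$. The
image of $\beta$ in $Y$ has distribution $\rho$. The proposition follows
from the continuity of translations in $L^1$ and dominated convergence.
\epf

\section{K\"ahler metrics on the base}

Let $\omega_{B,R}$ be the current of Theorem \ref{GTZ} for $M_R$, and
$B_R\subset\PP(V)$ the set of regular values. We determine $\omega_{B,R}$
outside a set of small measure by comparing it with explicit forms. To a
semipositive $(1,1)$-form $\omega$ we associate the rescaled symmetric
tensor
\[
g[\omega]=\frac{4\pi}{T}\,\omega(\cdot,I\cdot),
\]
where $I$ is the complex structure. For a real function $\phi$ this gives
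$g[T\,d\phi\wedge d^c\phi]=d\phi^2+(d\phi\circ I)^2$.

\subsection{The model forms}

Consider the convex function
\[
\psi(x)=\max_{\xi\in\Delta^d}
\Big(\langle\xi,x\rangle-\tfrac12|\xi|^2\Big),\qquad x\in\R^d .
\]
Its gradient is the nearest point projection to $\Delta^d$. Let $\psi_T$
be its convolution with a smooth even probability density supported in
the ball of radius $1/T$. Then $\nabla\psi_T$ takes values in $\Delta^d$,
the Hessian satisfies $0\leq\psi_T''\leq\operatorname{Id}$, and
$\nabla\psi_T(x)=x$ at the points of $\Delta^d$ whose distance from the
boundary exceeds $1/T$.

Let $\eta=(\eta_0,\dots,\eta_d)$ be K\"ahler forms on the spaces
$\PP(V_m)$, in the hyperplane classes. Write $\eta_m=dd^c\lambda^\eta_m$,
where $\lambda^\eta_m-\lambda_m$ is a smooth function on $\PP(V_m)$.
Define $x^\eta$ from $\lambda^\eta$ as in \eqref{coordinates}. Let
$\rho_\eta$ be the probability measure $\prod\eta_m^{k_m-1}$ on $Y$.

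\begin{definition}
{\bf The model form} on $\mathcal U$ is
\[
\theta_\eta=dd^c\big(\lambda^\eta_d+T\psi_T(x^\eta)\big).
\]
When $\lambda^\eta=\lambda$, we denote it by $\theta_0$. We also put
$F=\nabla\psi_T(x)\colon\mathcal U\to\Delta^d$.
\end{definition}

\begin{lemma}\label{model}
Fix $\eta$. Then
\begin{description}
\item[(i)] $\theta_\eta$ extends to a smooth semipositive form on
$\PP(V)$ in the class $h$. The map $F$ extends smoothly to $\PP(V)$, and
$|dF|^2\leq g[\theta_0]$ as quadratic forms.
\item[(ii)] Let $K$ be a compact subset of the interior of $\Delta^d$.
As $R\to\infty$, we have $g[\theta_\eta]\to|dx|^2$ and
$|dx|^2\leq(1+o(1))\,g[\theta_\eta]$, uniformly on $K\times P$.
\item[(iii)] $\|\theta_\eta^n-\mk\otimes\tilde\rho_\eta\|_{TV}\to0$ as
$R\to\infty$.
\end{description}
\end{lemma}

\pf View $\Psi=\lambda_d+T\psi_T(x)$ as a smooth function of
$\lambda\in\R^{d+1}$. Adding a constant to all $\lambda_m$ adds the same
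constant to $\Psi$, and
$\partial\Psi/\partial\lambda_m=\mu_m(\nabla\psi_T(x))\geq0$. Therefore
\begin{equation}\label{theta}
\theta_\eta=\sum_{m=0}^d\mu_m\big(\nabla\psi_T(x^\eta)\big)\,\eta_m
+T\sum_{l,m=1}^d(\psi_T'')_{lm}(x^\eta)\,dx^\eta_l\wedge d^cx^\eta_m
\ \geq0 .
\end{equation}
The function $\Psi$ is an average of bounded translates of
\[
\lambda_d+T\psi(x)=\max_{\xi\in\Delta^d}
\Big(\sum_m\mu_m(\xi)\lambda_m-\frac T2|\xi|^2\Big).
\]
If $\lambda_m<\lambda_l-dT$, the maximizer has $\mu_m(\xi)=0$. Otherwise,
moving the weight $\mu_m(\xi)$ to the index $l$ would increase the sum by
more than $dT\mu_m(\xi)$, and change the quadratic term by at most this
amount. So $\Psi$ does not depend on $\lambda_m$ when $\lambda_m$ is far
enough below $\max_l\lambda_l$. It follows that $\Psi(\lambda^\eta)$ is
smooth on $V\setminus0$. It is the potential of a smooth metric on
$\mathcal O(1)$, with curvature $\theta_\eta$. The functions
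$\mu_m(F)=\partial\Psi/\partial\lambda_m$ are smooth for the same reason.
Finally, $(\psi_T'')^2\leq\psi_T''$ and \eqref{theta} give
$|dF|^2\leq g[\theta_0]$. This proves (i).

The difference $x^\eta-x$ is $T^{-1}$ times a fixed smooth function on
$Y$. Hence, on $K\times P$ and for large $R$,
\[
g[\theta_\eta]=|dx^\eta|^2+|dx^\eta\circ I|^2
+\frac{4\pi}T\sum_m\mu_m(x^\eta)\,\eta_m(\cdot,I\cdot).
\]
The 1-forms $T\,dx_m^\eta\circ I$ are $(\C^*)^d$-invariant and vanish on
the orbits of $\R^d_{>0}$. So they are pulled back from fixed forms on
$P$, and $g[\theta_\eta]\to|dx|^2$. The functions $\mu_m$ are bounded
below on $K$, which gives $|dx-dx^\eta|^2\leq CT^{-1}g[\theta_\eta]$.
This proves (ii).

On the same set, since $n=d+\sum(k_m-1)$,
\begin{equation}\label{volume}
\theta_\eta^n=n!\prod_{m=0}^d
\frac{\mu_m(x^\eta)^{k_m-1}\,\eta_m^{k_m-1}}{(k_m-1)!}
\wedge\prod_{m=1}^d\big(dx^\eta_m\wedge T\,d^cx^\eta_m\big).
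\end{equation}
On the orbits of $U(1)^d$, the form $T\,d^cx_m^\eta$ restricts to
$d\arg t_m/2\pi$. So the density of \eqref{volume} converges uniformly on
$K\times P$ to that of $\mk\otimes\tilde\rho_\eta$. Both measures have
total mass 1, and $K$ is arbitrary. This proves (iii). \epf

\subsection{Comparison with the model}

The comparison rests on a familiar observation about the equality case
in the inequality of arithmetic and geometric means.

\begin{lemma}\label{AMGM}
For every $\delta>0$ there is $\delta'>0$, depending only on $\delta$ and
$n$, with the following property. In the situation of Theorem \ref{GTZ},
let $\theta$ be a smooth semipositive form in the class $h$ with
$\|\theta^n-\nu\|_{TV}\leq\delta'$. Then
$(1+\delta)^{-1}\theta\leq\omega_B\leq(1+\delta)\theta$ outside a set of
$\nu$-measure at most $\delta$.
\end{lemma}

\pf Let $A\geq G\geq0$ be the arithmetic and geometric means of the
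eigenvalues of $\theta$ with respect to $\omega_B$. By \eqref{mass},
$\int A\,d\nu=1$. Also $\int|G-1|\,d\nu\leq\int|G^n-1|\,d\nu\leq\delta'$.
Hence $\int(A-G)\,d\nu\leq\delta'$, and
\[
(A-G)+|G-1|\leq\sqrt{\delta'}
\]
outside a set of measure $2\sqrt{\delta'}$. The only non-negative
$n$-tuple with $A=G=1$ is $(1,\dots,1)$. By compactness, the displayed
inequality forces all eigenvalues to be close to 1 when $\delta'$ is
small. \epf

\begin{proposition}\label{base}
Equip $B_R$ with the metric $g_R=g[\omega_{B,R}]$, its length metric
$\dist_R$ and the measure $\nu_R$. As $R\to\infty$,
\begin{description}
\item[(i)] $(\|dF\|-1)_+\to0$ in measure on $B_R$;
\item[(ii)] $\big(\dist_R(p,q)-|F(p)-F(q)|\big)_+\to0$ in measure on
$B_R\times B_R$.
\end{description}
\end{proposition}

\pf Let $K$ be a compact convex body in the interior of $\Delta^d$. By
Proposition \ref{measure}, it suffices to prove both statements on
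$K\times P$, for the measure $\mk\otimes\tilde\rho$. For large $R$ we
have $F=x$ on this set. Fix a metric $g_P$ on $P$, and put
$g_0=|dx|^2+g_P$. The measures $\mk\otimes\tilde\rho$ and $\vol_{g_0}$
have the same null sets on $K\times P$, so they define the same notion of
convergence in measure.

Let $\delta>0$, and take $\delta'$ from Lemma \ref{AMGM}. By Yau's
theorem \cite{Yau}, every smooth positive probability measure on
$\PP(V_m)$ has the form $\eta_m^{k_m-1}$. So we can choose $\eta$ with
$\|\rho_\eta-\rho\|_{TV}<\delta'$. By Proposition \ref{measure} and Lemma
\ref{model} (iii), $\|\theta_\eta^n-\nu_R\|_{TV}<\delta'$ for large $R$.
Then
\[
(1+\delta)^{-1}g[\theta_\eta]\leq g_R\leq(1+\delta)\,g[\theta_\eta]
\]
outside a set of $\nu_R$-measure $\delta$. Since $\delta$ is arbitrary,
Lemma \ref{model} (ii) gives (i). It also shows that the functions
\[
\phi_R=\big\|\,g_R-|dx|^2\,\big\|_{g_0}^{1/2}
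\]
tend to 0 in measure on $K\times P$.

On $K\times P$ we have $g[\theta_0]\leq Cg_0$ by Lemma \ref{model} (ii),
and $\vol_{g_0}\leq C\theta_0^n$ by \eqref{volume}, with $C$ independent
of $R$. By \eqref{mass},
\[
\int_{K\times P}\|g_R\|_{g_0}\,d\vol_{g_0}
\leq C^2\int_{B_R}(\tr_{\theta_0}\omega_{B,R})\,\theta_0^n=C^2n,
\]
where the second integrand means $n\,\omega_{B,R}\wedge\theta_0^{n-1}$.
So $\phi_R$ is bounded in $L^2(K\times P,g_0)$, and therefore tends to 0
in $L^1$.

For $p,q\in K\times P$, a minimal $g_0$-geodesic $\gamma_{pq}$ stays in
$K\times P$ and projects to a straight segment in $K$. The complement of
$B_R$ is a finite union of submanifolds of real codimension at least 2.
For fixed $p\in B_R$, the directions of the geodesics which meet it
before the cut locus thus form a null set. So $\gamma_{pq}\subset B_R$
for almost all pairs, and for these pairs
\[
\dist_R(p,q)\leq|x(p)-x(q)|+\int_{\gamma_{pq}}\phi_R\,ds .
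\]
Apply \eqref{segment} on the fixed manifold $(\R^d\times P,g_0)$. It
shows that the last term tends to 0 in $L^1$ as a function of $(p,q)$.
This proves (ii). \epf

\section{Collapsing of manifolds of $K3^{[n]}$ type}\label{S:proofs}

In this section we prove the main result (Theorem \ref{precise}), and
deduce Theorems \ref{main} and \ref{satake} from it.

\subsection{Convergence to a simplex}

Fix the data of Subsection \ref{S:systems}, allowing the degenerate case.
Choose ample classes $\kappa_R$ on $M_R$. Let $\omega_{R,\epsilon}$ be
the Ricci-flat K\"ahler form in the class $\pi^*h+\epsilon\kappa_R$.

\begin{theorem}\label{precise}
There are numbers $\epsilon(R)>0$ such that the hyperk\"ahler manifolds
$(M_R,\,g[\omega_{R,\epsilon}])$ converge to $(\Delta^d,\mk)$ in the
measured Gromov--Hausdorff sense, as $R\to\infty$ with
$0<\epsilon\leq\epsilon(R)$.
\end{theorem}

\pf By Lemma \ref{fibers}, we can choose $\epsilon(R)$ such that, for all
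$\epsilon\leq\epsilon(R)$, the inequalities
\[
\dist(p,q)\leq\dist_R(\pi(p),\pi(q))+1/R,\qquad\|d\pi\|\leq1+1/R
\]
hold outside sets of measure $1/R$ in $M_R\times M_R$ and $M_R$. We check
the assumptions of Lemma \ref{criterion} for the smooth maps
$f=F\circ\pi$. Assumption (i) follows from Proposition \ref{measure},
since $f_*\vol=F_*\nu_R$. Assumption (ii) follows from Proposition
\ref{base} (ii). By Proposition \ref{base} (i), $(\|df\|-1)_+\to0$ in
measure. By Lemma \ref{model} (i) and Lemma \ref{fibers} (ii),
\[
\int_{M_R}\|df\|^2\,d\vol
\leq\int_{M_R}\tr_{\omega_{R,\epsilon}}\pi^*\theta_0\,d\vol\leq2n .
\]
So $(\|df\|-1)_+\to0$ in $L^1$, which is assumption (iii). \epf

\noindent{\bf Proof of Theorem \ref{main}:} It remains to satisfy
\eqref{admissible}. For $n=2ad+1$, $2ad$ and $2ad-1$, take
$(p_j)=(0,0,0,0)$, $(1,0,0,0)$ and $(1,0,1,0)$ respectively. When $d=1$
and $a=\lfloor n/2\rfloor$, this gives $k_0=\lceil n/2\rceil$ and
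$k_1=\lfloor n/2\rfloor+1$.

Now let $n\geq4d^{3/2}$, and put $a=\lceil(n-1)/2d\rceil$. Then
$0\leq2ad+1-n\leq2d-1$. By Lagrange's four-square theorem,
$2ad+1-n=\sum p_j^2$ for some $p_j\geq0$, and then
$p_j+p_{j+1}\leq\sqrt{4d-2}$. We have $\sqrt{4d-2}<d+1$, and
\[
\sqrt{4d-2}\leq2\sqrt d-\frac1{2\sqrt d}\leq\frac{n-1}{2d}\leq a .
\]
Thus \eqref{admissible} holds. \epf

\subsection{The limit of the periods}\label{S:periods}

We need one property of $\overline{\Gamma\backslash\mathcal D}$. Let
$\ell_j,\ell_j^*\in\Lambda_\Q$, $j=1,2,3$, be isotropic vectors which
span three mutually orthogonal hyperbolic planes, with
$(\ell_j,\ell_j^*)>0$. Consider the positive 3-planes
\begin{equation}\label{chamber}
W=\langle\ell_1+t_1\ell_1^*,\ \ell_2+t_2\ell_2^*,\
\ell_3+t_3\ell_3^*\rangle,\qquad0<t_1\leq t_2\leq t_3\leq1 .
\end{equation}

\begin{lemma}\label{cusp}
As $t_2/t_3\to0$, the planes \eqref{chamber} converge in
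$\overline{\Gamma\backslash\mathcal D}$ to a point which depends only on
the $\Gamma$-orbit of the isotropic plane $\langle\ell_1,\ell_2\rangle$.
\end{lemma}

\pf Changing the sign of the form on $W^\perp$ gives a Euclidean metric
on $\Lambda_\R$, and hence on the adjoint representation
$\bigwedge^2\Lambda_\R$. The Satake embedding takes $W$ to the dual of
this metric, as a point of $\PP(\Sym^2\bigwedge^2\Lambda_\R)$. The planes
\eqref{chamber} form a Weyl chamber of a $\Q$-split torus, so they lie in
a Siegel set. On the closure of a Siegel set, the Satake topology is
induced by this embedding (\cite{Satake}). The vectors $\ell_j,\ell_j^*$
are orthogonal for the Euclidean metric, with squared lengths
proportional to $t_j$ and $t_j^{-1}$, and the metric on their orthogonal
complement is constant. So the image of $W$ converges to
$[(\ell_1\wedge\ell_2)^2]$, which is a rational boundary component
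consisting of one point. \epf

\begin{lemma}\label{eichler}
Call an isotropic plane in $\Lambda_\Q$ {\bf split} if it has a basis
$\ell,e\in\Lambda$ such that pairing with $\ell$ and $e$ maps $\Lambda$
onto $\Z^2$. Then $\Gamma$ acts transitively on split planes.
\end{lemma}

\pf The group $\Gamma$ contains all isometries which preserve the
orientation of positive 3-planes and act trivially on
$\Lambda^*/\Lambda$ (\cite[Section 9]{Markman11}). By Eichler's criterion
(\cite[Proposition 3.3]{GHS}), in an even lattice containing $U^2$ such
isometries act transitively on isotropic vectors of divisibility 1. Write
$\Lambda=U\oplus\Lambda'$, and move $\ell$ to a standard isotropic vector
of $U$. Then $e\in\Z\ell\oplus\Lambda'$, and its component in $\Lambda'$
is isotropic of divisibility 1. Since $\Lambda'$ still contains $U^2$,
the criterion applies again. \epf

\noindent{\bf Proof of Theorem \ref{satake}:} We use two cases of the
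construction of Subsection \ref{S:systems}. The first has $d=1$ and
$a=\lfloor n/2\rfloor$, and the second is the degenerate case $d=n$. Now
both $R'$ and $R$ vary. In each case the manifolds $M_R$ are fibers of a
smooth projective family over $(\C\setminus\{0,1\})^2$, the relative
moduli space (\cite[Sections 4.3 and 6.2]{HL}) or the relative Hilbert
scheme. Let $\kappa$ be a relatively ample class. Over the quadrant
$R',R>1$, choose a constant marking in the fixed component of the marked
moduli space.

The curve $E_R$ has a rectangular period lattice. So $H^{1,0}(E_R)$ is
spanned by $\alpha+\sqrt{-1}\,s\beta$, where $\alpha,\beta$ is a constant
integral basis, and $s=s(R)\to\infty$ as $R\to\infty$. Use primes for the
same objects on $E_{R'}$. The space $H^1(E_{R'},\Q)\otimes H^1(E_R,\Q)$
embeds in $\Lambda_\Q$, and the class of the symplectic form has real and
imaginary parts
\[
\alpha'\otimes\alpha-ss'\,\beta'\otimes\beta,\qquad
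s\,\alpha'\otimes\beta+s'\,\beta'\otimes\alpha .
\]
Put $\ell_2=-\beta'\otimes\beta$, $\ell_2^*=\alpha'\otimes\alpha$,
$\ell_3=\alpha'\otimes\beta$ and $\ell_3^*=\beta'\otimes\alpha$. A class
which has type $(1,1)$ for all $R',R$ is orthogonal to these four
vectors. This applies to $\ell_1=\pi^*h$ and to $\kappa$. Choose
$c\in\Q$ such that $\ell_1^*=\kappa-c\ell_1$ is isotropic. The period of
$\omega_{R,\epsilon}$ is then spanned by the vectors
$\ell_j+t_j\ell_j^*$, with
\[
t_1=\frac{\epsilon}{1+c\epsilon},\qquad t_2=\frac1{ss'},\qquad
t_3=\frac{s'}{s}.
\]
Take $R'_i\to\infty$. By Theorem \ref{precise}, applied for each fixed
$R_i'$, we can choose $R_i$ so large and $\epsilon_i$ so small that the
manifold is at Gromov--Hausdorff distance less than $1/i$ from
$\Delta^d$, and $t_1\leq t_2\leq t_3\leq1$. Since
$t_2/t_3=(s')^{-2}\to0$, Lemma \ref{cusp} applies. By Lemma
\ref{eichler}, it remains to check that $\langle\ell_1,\ell_2\rangle$ is
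split in both cases.

Let $e\in H^2(S_R,\Z)$ be a primitive multiple of $\ell_2$. By
unimodularity, there is $\xi\in H^2(S_R,\Z)$ with $\xi\cdot e=1$. Let
$C\subset S_R$ be the strict transform of the ramification curve over
$u=1$. It maps isomorphically to the $v$-line, is disjoint from
$C_1,\dots,C_4$, and satisfies $C\cdot e=0$.

In the degenerate case, $\ell_1$ is the class of a fiber of $v$. So $C$
has pairings $(1,0)$ with $(\ell_1,e)$, while $\xi$ has pairing 1 with
$e$. In the case $d=1$, we have $C\cdot H=1$. Hence the Mukai vectors
\[
(1,C,0)\quad\text{and}\quad\big(0,\ \xi-(\xi\cdot H)C,\ 0\big)
\]
are orthogonal to $(0,H,1)$. Their pairings with $\ell_1=\pm(0,0,1)$ and
$(0,e,0)$ are $(\mp1,0)$ and $(0,1)$. So both planes are split, and the
two sequences of periods have the same limit. Rescaling the metrics to
diameter 1 does not change the periods. This finishes the proof. \epf

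\begin{remark}
Theorem \ref{satake} concerns the moduli space of all hyperk\"ahler
metrics. Odaka and Oshima also consider moduli spaces with a fixed
polarization. In our sequences the K\"ahler class and the complex
structure degenerate together, and we make no claim about the polarized
problem. For the same reason, Theorem \ref{main} is consistent with
\cite{KLSV}.
\end{remark}

\begin{question}
Theorem \ref{main} gives all dimensions $1\leq d<n$ when $n\leq3$. In
general it gives only dimensions $d\leq(n+1)/2$. Can manifolds of
$K3^{[n]}$ type collapse to a space of dimension strictly between
$(n+1)/2$ and $n$?
\end{question}

\begin{question}
Which probability measures on a segment arise as limits of irreducible
hyperk\"ahler $4n$-manifolds? For $n=1$, the limit measures were studied
in \cite{HSZ}.
\end{question}

\end{document}
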